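# Exponential mixing for Viana maps, with and without singularities in the base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the absolutely continuous invariant measure of the Viana map $(\theta,x)\mapsto(\beta\theta \bmod 1,\ a+\alpha\sin2\pi\theta-x^2)$ has exponential decay of correlations for Hölder observables, and exponential large deviations, for every real $\beta\ge16$. The same holds over a high iterate of a Misiurewicz–Thurston map. When one observable is only bounded, we obtain the rate $e^{-\tau\sqrt n}$ for all the maps considered by Alves and Schnellmann, and show that the exponent $1/2$ cannot be improved in general.

## 1. Introduction

Let $Q_a(x)=a-x^2$. Fix $a\in(1,2)$ and $b\in(1,2]$ such that $Q_a$ and $Q_b$ are non-renormalizable and have strictly preperiodic critical points. Put $I_b=[Q_b^2(0),Q_b(0)]$. We study

$$F_1(\theta,x)=(\beta\theta\bmod 1,\ a+\alpha\sin 2\pi\theta-x^2),\qquad \theta\in[0,1),$$

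$$F_2(\theta,x)=(Q_b^k(\theta),\ a+\alpha s(\theta)-x^2),\qquad\theta\in I_b .$$

As in [S2, AS], the coupling $s:I_b\to[-1,1]$ has the form $h\circ\Phi$. Here $\Phi$ is the distribution function of the absolutely continuous invariant probability (acip) of $Q_b$, and $h$ is $C^2$ with $h'\neq0$.

Let $R$ be the maximum of $a+\alpha\sin2\pi\theta$, respectively of $a+\alpha s(\theta)$. For small $\alpha$ the strip $M=\{|x|\le R\}$ is forward invariant, and we work on it.

Fix $\gamma\in(0,1]$ and let $\|\cdot\|_\gamma$ be the Hölder norm. For an invariant probability $\mu$ put

$$\operatorname{Cor}_n(\varphi,\psi)=\int\varphi\cdot\psi\circ F^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu,$$

$$\Gamma(n)=\sup\{|\operatorname{Cor}_n(\varphi,\psi)|:\ \|\varphi\|_\gamma\le1,\ \|\psi\|_\infty\le1\}.$$

### Known results

Viana [V] introduced $F_1$ for integers $\beta\ge16$ and proved that it has two positive Lyapunov exponents. This was extended to integers $\beta\geq2$ in [BST], and to real $\beta$ and to $F_2$ by Schnellmann [S1, S2].

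**Theorem (Alves–Schnellmann [AS]).** *There are $\beta_a<2$ and $k_0$ with the following property. For $\beta>\beta_a$, respectively $k\ge k_0$, and all small $\alpha>0$, the map $F_1$, respectively $F_2$, has a unique acip $\mu$. It is mixing and its basin has full Lebesgue measure. Moreover $\Gamma(n)\le Ce^{-\tau n^{\eta}}$, with $\eta=1/3$ for $F_1$ and any $\eta<1/9$ for $F_2$. Large deviations of Hölder observables are $O(e^{-\tau' n^{\eta/(\eta+2)}})$.*

For integer $\beta$, the best rate I know of is Gouëzel's $e^{-\tau\sqrt n}$ [G], even when both observables are smooth. The possibility of a faster rate is raised in Luzzatto's survey [L]. Large deviation bounds for such systems were sharpened in [AF, CDM], but remain stretched exponential. Exponential mixing is known for other invariant measures of Viana maps: those constructed by Pinheiro [P], and the measure of maximal entropy (Delplanque–Li [DL]).

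### New results

**Theorem A.** *Let $F=F_1$ with any real $\beta\ge16$, or $F=F_2$ with $k\ge k_1(a,b,s)$, and let $\alpha>0$ be small. There are $C,\tau>0$ such that the following hold.*

1. *For all $\gamma$-Hölder $\varphi,\psi$,*
$$|\operatorname{Cor}_n(\varphi,\psi)|\le Ce^{-\tau n}\|\varphi\|_\gamma\|\psi\|_\gamma .$$
2. *For every continuous $\psi$ and every $\epsilon>0$ there are $C',\tau'>0$ with*
$$\mu\Big\{\Big|\frac1n\sum_{j<n}\psi\circ F^j-\int\psi\,d\mu\Big|>\epsilon\Big\}\le C'e^{-\tau' n}.$$
*The same bound holds for the Lebesgue measure of this set.*
3. *For every $x\in[-R,R]$, with $d\theta$ normalized,*
$$\Big|\int\psi(F^n(\theta,x))\,d\theta-\int\psi\,d\mu\Big|\le Ce^{-\tau n}\|\psi\|_\gamma .$$

This includes Viana's original skew products.

**Theorem B.**

1. *For both maps, in the whole parameter range of [AS], $\Gamma(n)\le Ce^{-\tau\sqrt n}$.*
2. *For $F_1$ and every $\beta\ge16$ there are arbitrarily small $\alpha>0$ for which $\Gamma(n)\ge e^{-C\sqrt n}$ for all large $n$.*

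So Theorem A(1) is false in general if $\psi$ is only bounded. I do not prove exponential mixing for $\beta<16$, for $k<k_1$, or for perturbations that are not skew products.

### Method

On densities, the fibre map acts with the unbounded weight $1/|2x|$. On fibrewise distribution functions it acts with weight $\pm1$, as in kneading theory [BR]. We show that the resulting signed operator is quasi-compact on $H^\sigma(\mathbb R^2)$ for $\sigma$ slightly below $1/2$. In this space a neighbourhood of the fold contributes an operator of small norm, so no estimate on critical recurrence is needed at this step.

The Cauchy–Schwarz estimate over inverse branches adapts Tsujii's idea of virtual expansion [T]. The use of Sobolev spaces of low order for discontinuous maps follows [Th]. Theorem A uses only the qualitative part of [AS], namely that $\mu$ is a mixing acip with basin of full measure.

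## 2. A general criterion

Let $I=[0,1]$ and $F(\theta,x)=(g(\theta),f(\theta)-x^2)$. Functions on $I$ are extended by zero, and $\|u\|_{BV}=\|u\|_1+\operatorname{Var}u$. We make five assumptions.

**(A1)** Up to a finite set, $I$ is a finite union of open intervals on each of which $g:I\to I$ is $C^1$ with $|g'|\ge\lambda>8$. The function $p=1/|g'|$ has bounded variation; it may tend to $0$ at endpoints. The function $f$ is continuous, and is $C^1$ on the closure of each interval.

**(A2)** For some probability density $\rho\in BV$ and some $r<1$, the operator $\mathcal Pu(\theta')=\sum_{g(\theta)=\theta'}p(\theta)u(\theta)$ satisfies
$$\Big\|\mathcal P^nu-\rho\int u\Big\|_{BV}\le Cr^n\|u\|_{BV}.$$

**(A3)** We have $\min f>0$, and $R=\max f$ satisfies $R^2-R<\min f$.

By (A3), $R<2$ and $M=I\times[-R,R]$ is forward invariant. Also, all preimages of points of $\widehat M=I\times[-2,2]$ lie in $\widehat M$.

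Suprema over $\theta$ will ignore a countable set. Sums over $F^n(w)=z$ run over the preimages at which $DF^n$ exists and is invertible. For such a preimage, write $z_j=(\theta_j,x_j)=F^{n-j}(w)$ for the backward orbit, and put $p_n(w)=1/|(g^n)'(\theta_n)|$. A line of slope $v_0=v$ at $z$ pulls back to lines of slope $v_j$ at $z_j$, where

$$g'(\theta_j)\,v_{j-1}=f'(\theta_j)-2x_jv_j. \tag{1}$$

**(A4)** There are $K>K_0:=\|f'\|_\infty/(\lambda-4)$ and $\kappa<1$ such that, for all $z\in\widehat M$, $v\in\mathbb R$ and $n\ge1$,
$$\sum_{F^n(w)=z,\ |v_1|,\dots,|v_n|\le K}p_n(w)\le C\kappa^n .$$

**(A5)** $F|_M$ has a mixing acip $\mu$ whose basin has full Lebesgue measure in $M$.

**Theorem C.** *Under (A1)–(A5), the conclusions of Theorem A hold. In (3), $d\theta$ may be replaced by any probability with a $BV$ density.*

Sections 3–5 prove Theorem C. Section 6 verifies its hypotheses for $F_1$ and $F_2$.

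## 3. Sobolev preliminaries

Let $0<\sigma<1/2$ and $d\in\{1,2\}$. On $H^\sigma(\mathbb R^d)$ we use the norm $\|u\|^2=[u]^2+\|u\|_2^2$, where

$$[u]^2=\int|\zeta|^{2\sigma}|\hat u(\zeta)|^2d\zeta=c_{\sigma,d}\iint\frac{|u(z)-u(z')|^2}{|z-z'|^{d+2\sigma}}\,dz\,dz' .$$

The double integral shows that bounded Lipschitz functions are multipliers. It also shows that composition with a bi-Lipschitz homeomorphism changes $[\,\cdot\,]$ and $\|\cdot\|$ by factors depending only on $\sigma$ and the bi-Lipschitz constant. For an invertible matrix $A$,

$$[u\circ A]^2=|\det A|^{-1}\int|A^T\zeta|^{2\sigma}|\hat u(\zeta)|^2d\zeta. \tag{2}$$

For a finite family of bounded Lipschitz functions $\chi_i$,

$$\begin{aligned}\textstyle\sum\chi_i^2\le1\ &\Longrightarrow\ \textstyle\sum\|\chi_iu\|^2\le2\|u\|^2+C_\chi\|u\|_2^2,\\ \textstyle\sum\chi_i^2=1\ &\Longrightarrow\ \textstyle\|u\|^2\le2\sum\|\chi_iu\|^2+C_\chi\|u\|_2^2.\end{aligned} \tag{3}$$

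Both inequalities follow by inserting
$$(\chi u)(z)-(\chi u)(z')=\chi(z)\big(u(z)-u(z')\big)+\big(\chi(z)-\chi(z')\big)u(z')$$
into the double integral.

**Lemma 1.** *Let $T$ be a linear operator on functions on $\mathbb R$, with norms at most $A_1,A_\infty,A_V$ on $L^1,L^\infty,BV$. Then*
$$\|T\|_{L^2}\le(A_1A_\infty)^{1/2},\qquad \|T\|_{H^\sigma}\le C_\sigma A_\infty^{1/2}A_1^{1/2-\sigma}A_V^{\sigma}.$$
*Acting in one of two variables, $T$ has norm at most $C_\sigma(\|T\|_{L^2}+\|T\|_{H^\sigma})$ on $H^\sigma(\mathbb R^2)$.*

*Proof.* The first bound is the Riesz–Thorin theorem.

Let $\Delta_j$, $j\ge0$, be Littlewood–Paley projections, and let $\tilde\Delta_j$ be wider ones with $\tilde\Delta_j\Delta_j=\Delta_j$. They are uniformly bounded on $L^1$ and $L^\infty$, and
$$\|\tilde\Delta_lu\|_{BV}\le C2^l\|u\|_1,\qquad\|\Delta_ju\|_1\le C2^{-j}\|u\|_{BV}.$$
So $\Delta_jT\tilde\Delta_l$ has norm at most $C\min(A_1,2^{l-j}A_V)$ on $L^1$, and at most $CA_\infty$ on $L^\infty$. Interpolating, and using Young's inequality for sequences, we get
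$$\|T\|_{H^\sigma}\le CA_\infty^{1/2}\sum_{i\in\mathbb Z}2^{i\sigma}\min(A_1,2^{-i}A_V)^{1/2}.$$
Summing the two geometric series gives the second bound.

For the last assertion, take the Fourier transform in the other variable. ∎

In particular, multiplication by a function $\chi$ of one variable has norm at most $C_\sigma(\sup|\chi|+\operatorname{Var}\chi)$. Compactly supported $BV$ functions therefore lie in $H^\sigma(\mathbb R)$.

Let $H\subset H^\sigma(\mathbb R^2)$ and $H_0\subset H^\sigma(\mathbb R)$ be the closed subspaces of functions vanishing outside $M$ and $I$ respectively. The inclusion $H\subset L^2$ is compact, and $C_c^\infty(\operatorname{int}M)$ is dense in $H$.

## 4. The signed operator

For $U\in H$ define
$$\mathcal MU(z)=-\sum_{F(\theta,x)=z}p(\theta)\operatorname{sgn}(x)\,U(\theta,x).$$

We have $\mathcal M=\mathcal{PSK}$, where:

- $\mathcal K$ acts in $x$, by $\mathcal Ku(y)=1_{(-R^2,0)}(y)\big(u(-\sqrt{-y})-u(\sqrt{-y})\big)$;
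- $\mathcal SU(\theta,y)=U(\theta,y-f(\theta))$, with $f$ extended to a Lipschitz function on $\mathbb R$;
- $\mathcal P$ acts in $\theta$.

Lemma 1 applies to $\mathcal K$ and $\mathcal P$, and $\mathcal S$ is a bi-Lipschitz change of variables. Hence $\mathcal M$ is bounded on $H$ and on $L^2(M)$. Put

$$B_n=\sup_{z\in\widehat M,\ \zeta\ne0}\ \sum_{F^n(w)=z}p_n(w)^2\,|\det DF^n(w)|\left(\frac{|\zeta|}{|DF^n(w)^T\zeta|}\right)^{2\sigma}.$$

**Lemma 2.** *If $\sigma$ is close enough to $1/2$, then $B_n\to0$.*

*Proof.* By homogeneity and continuity it suffices to take $\zeta=(-v,1)$. Put $J=\prod_{j=1}^n(-2x_j)$, so that $|J|\le4^n$, and write $\langle v\rangle=\sqrt{1+v^2}$. By (1), $DF^n(w)^T\zeta=J\cdot(-v_n,1)$. The summand in $B_n$ is therefore
$$p_n(w)\,|J|^{1-2\sigma}\big(\langle v\rangle/\langle v_n\rangle\big)^{2\sigma}.$$

Equation (1) also gives
$$|v_j|-K_0\ge\tfrac\lambda4\big(|v_{j-1}|-K_0\big).$$
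So a slope that leaves $[-K,K]$ never returns, and it grows geometrically. Let $j$ be the last index with $|v_j|\le K$, and let $j=0$ if there is none. Then
$$\langle v\rangle/\langle v_n\rangle\le C(4/\lambda)^{n-j}.$$

The preimages with a given $j$ have total weight $\sum p_n\le C\kappa^j2^{n-j}$. This follows from (A4) for the first $j$ steps, and from $\sup_i\|\mathcal P^i1\|_\infty<\infty$ for the remaining ones. Hence
$$B_n\le C\,4^{(1-2\sigma)n}\sum_{j=0}^n\kappa^j\big(2(4/\lambda)^{2\sigma}\big)^{n-j}.$$
Choose $\sigma<1/2$ with $4^{1-2\sigma}\kappa<1$ and $\lambda^{2\sigma}>8$. ∎

We fix such a $\sigma$ from now on.

**Proposition 3.** *The essential spectral radius of $\mathcal M$ on $H$ is less than $1$.*

*Proof.* In this proof $C$ depends only on $\sigma$, while $C'$ may depend on everything except $U$.

**Step 1: removing the singularities.** For $\delta>0$ let $e(t)=\min(1,(t/\delta-1)_+)$. Define $\mathcal M_\delta$ by replacing $p(\theta)$ with $(p(\theta)-\delta)_+\,e(|x|)$ in the definition of $\mathcal M$. It factors as $\mathcal P_\delta\mathcal S\mathcal K_\delta$.

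The differences $\mathcal P-\mathcal P_\delta$ and $\mathcal K-\mathcal K_\delta$ are bounded on $L^1$, $L^\infty$ and $BV$, uniformly in $\delta$. The first has weight $\min(p,\delta)$, so its norm on $L^\infty$ is $O(\delta)$. The second only involves $|x|\le2\delta$, so its norm on $L^1$ is at most $4\delta$. By Lemma 1,
$$\|\mathcal M-\mathcal M_\delta\|_{H\to H}\to0\qquad(\delta\to0). \tag{4}$$

We will prove that, for all $n$ and $\delta$,
$$\|\mathcal M_\delta^nU\|^2\le CB_n\|U\|^2+C'\|U\|_2^2. \tag{5}$$

**Step 2: branches.** Let $P(\theta)=\prod_{j<n}(p(g^j\theta)-\delta)_+$. For each $n$-cylinder of $g$ on which $P\not\equiv0$, let $Y$ be the smallest closed interval containing the points of that cylinder where $P>0$. These finitely many intervals have disjoint interiors.

For $j<n$, the function $p$ is bounded below on $g^j(\operatorname{int}Y)$ and has limits at its endpoints. So the corresponding branches of $g$ and $f$ are $C^1$ up to the endpoints. Extend them affinely to $C^1$ functions on $\mathbb R$. Composing the $n$ extended skew products gives a $C^1$ map $G_Y$ of $\mathbb R^2$ that equals $F^n$ over $\operatorname{int}Y$. Let $X_0,\dots,X_{n-1}$ be the successive second coordinates in this composition, viewed as functions of the initial point.

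A *branch* is a pair $\omega=(Y,\varepsilon)$ with $\varepsilon\in\{\pm1\}^n$. The restriction $G_\omega$ of $G_Y$ to $\{\varepsilon_jX_j>0\text{ for all }j\}$ is a diffeomorphism between open sets. Put
$$E_\omega=\prod_{j<n} e(\varepsilon_jX_j),\qquad D_\omega=(Y\times[-R,R])\cap\{\varepsilon_jX_j\ge\delta\text{ for all }j\}.$$
The set $D_\omega$ is compact, and
$$\mathcal M_\delta^nU=\sum_\omega\pm(P\,1_YE_\omega U)\circ G_\omega^{-1}.$$

For $z\in M$ let $\Omega(z)=\{\omega: z\in G_\omega(D_\omega)\}$. For $\omega\in\Omega(z)$ put $w_\omega=G_\omega^{-1}(z)$ and $A_\omega=DG_\omega(w_\omega)$. Let $p_\omega>0$ be the reciprocal of the modulus of the base derivative of $G_\omega$ at $w_\omega$. Then, for all $\zeta\neq0$,
$$\sum_{\omega\in\Omega(z)}p_\omega^2|\det A_\omega|\big(|\zeta|/|A_\omega^T\zeta|\big)^{2\sigma}\le2B_n. \tag{6}$$

Indeed, for each $\omega\in\Omega(z)$, the point $G_\omega^{-1}(z')$ lies over $\operatorname{int}Y$ either for all $z'$ slightly to the left of $z$, or for all $z'$ slightly to the right. These points are true $F^n$-preimages of $z'$, distinct for distinct $\omega$. Letting $z'\to z$ from each side gives (6).

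**Step 3: a local estimate.** For $\omega\in\Omega(z)$ choose a closed ball $N_\omega$ about $w_\omega$, inside the domain of $G_\omega$, so small that:

- $\|A_\omega^{-1}DG_\omega-\mathrm{Id}\|\le1/2$ on $N_\omega$;
- the function $P_\omega$, equal to $P$ on the part of $Y$ lying below $N_\omega$ and to $0$ elsewhere, satisfies $\sup P_\omega+\operatorname{Var}P_\omega\le4p_\omega$.

The second condition can be met because $P\le 1/|(g^n)'|$, and $P$ extends from $\operatorname{int}Y$ to a continuous function of bounded variation on $Y$.

By the first condition, $A_\omega^{-1}G_\omega|_{N_\omega}$ extends to a $2$-bi-Lipschitz homeomorphism of $\mathbb R^2$. To see this, compose its difference from the identity with the nearest-point projection onto $N_\omega$.

Choose an open neighbourhood $W_z$ of $z$ that lies in $G_\omega(N_\omega)$ for all $\omega\in\Omega(z)$ and misses $G_\omega(D_\omega)$ for all other $\omega$. Choose finitely many Lipschitz functions $\chi_i$ with $\sum\chi_i^2=1$, each of which either vanishes on $M$ or is supported in some $W_z$. Put
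$$U_{\omega,i}=1_YE_\omega\cdot(\chi_i\circ G_Y)\cdot U.$$

Fix $i$ with $\operatorname{supp}\chi_i\subset W_z$. Then
$$\chi_i\mathcal M_\delta^nU=\sum_{\omega\in\Omega(z)}u_\omega,\qquad u_\omega=\pm(P_\omega U_{\omega,i})\circ G_\omega^{-1},$$
and each of these $U_{\omega,i}$ is supported in $N_\omega$. The two conditions on $N_\omega$ give
$$[u_\omega\circ A_\omega]\le Cp_\omega\|U_{\omega,i}\|.$$
By Cauchy–Schwarz and (6), for every $\zeta\ne0$,
$$|\zeta|^{2\sigma}\Big|\sum_\omega\hat u_\omega(\zeta)\Big|^2\le2B_n\sum_\omega\frac{|A_\omega^T\zeta|^{2\sigma}}{p_\omega^2|\det A_\omega|}\,|\hat u_\omega(\zeta)|^2 .$$
Integrating and using (2), we obtain
$$[\chi_i\mathcal M_\delta^nU]^2\le CB_n\sum_\omega\|U_{\omega,i}\|^2. \tag{7}$$

**Step 4: summation.** For fixed $Y$, the squares of the functions $E_\omega\cdot(\chi_i\circ G_Y)$ sum to at most $1$ over $\varepsilon$ and $i$. After multiplication by a cutoff equal to $1$ on $M$, these functions are Lipschitz. So (3) gives
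$$\sum_{\varepsilon,i}\|U_{\omega,i}\|^2\le2\|1_YU\|^2+C'\|U\|_2^2.$$

Choose Lipschitz functions $\eta_Y(\theta)\in[0,1]$, equal to $1$ on $Y$, with at most two of them nonzero at any point. By Lemma 1 and (3),
$$\sum_Y\|1_YU\|^2\le C\sum_Y\|\eta_YU\|^2\le C\|U\|^2+C'\|U\|_2^2 .$$
Now sum (7) over $i$, and use the second part of (3) and the $L^2$ boundedness of $\mathcal M_\delta$. This proves (5).

**Step 5: conclusion.** Choose $n$ large using Lemma 2, and then $\delta$ small using (4). We get
$$\|\mathcal M^nU\|\le\tfrac12\|U\|+C'\|U\|_2.$$
Since $H\subset L^2$ is compact, $C'\|U\|_2\le\frac14\|U\|$ on a closed subspace of finite codimension. So $\mathcal M^n$ is within $3/4$ of an operator of finite rank. ∎

## 5. Proof of Theorem C

### Measures as pairs

Let $\nu=\int\nu_\theta\,d\theta$ be a finite complex measure on $M$ with absolutely continuous first marginal. Its *pair* $V=(m,U)$ is defined by
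$$m(\theta)=\nu_\theta(\mathbb R),\qquad U(\theta,x)=1_M(\theta,x)\,\nu_\theta((x,\infty)).$$
For $\psi\in C^1(M)$, Fubini's theorem gives
$$\int\psi\,d\nu=\langle V,\psi\rangle:=\int_Im(\theta)\psi(\theta,-R)\,d\theta+\int_MU\,\partial_x\psi . \tag{8}$$
Any pair $V$ of integrable functions is determined by the functional $\langle V,\cdot\rangle$.

For $y<f(\theta)$, the inequality $f(\theta)-x^2>y$ means $|x|<t:=\sqrt{f(\theta)-y}$. For almost every $y$, this set has $\nu_\theta$-mass $U(\theta,-t)-U(\theta,t)$ if $t<R$, and $m(\theta)$ if $t>R$. Hence the pair of $F_*\nu$ is
$$\mathcal L(m,U)=(\mathcal Pm,\ \mathcal MU+\mathcal Cm),\qquad \mathcal Cm=\mathcal P\big(m(\theta)1_{\{-R\le x<f(\theta)-R^2\}}\big).$$

For Lipschitz $X:I\to[-R,R]$, the map
$$m\mapsto m(\theta)1_{\{-R\le x<X(\theta)\}} \tag{9}$$
is bounded from $H_0$ to $H$. Indeed, it is obtained by shearing $m(\theta)1_{[-4,0)}(x)$ and then multiplying by $1_{[-R,R]}(x)$. So $\mathcal L$ is bounded on $\mathcal B=H_0\oplus H$.

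### The spectral gap

**Lemma 4.** *The spectral radius of $\mathcal M$ on $H$ is less than $1$.*

*Proof.* Let $\psi$ be smooth with $\int\psi\,d\mu=0$, and let $\xi\in\mathbb C$ have modulus $1$. Put $\psi_l=\frac1l\sum_{j<l}\xi^{-j}\psi\circ F^j$. This function is bounded, and continuous off finitely many vertical lines. So for $z$ in the basin of $\mu$ and every $l$,
$$\limsup_n|\psi_n(z)|\le\lim_n\frac1n\sum_{j<n}|\psi_l(F^jz)|=\int|\psi_l|\,d\mu .$$
By mixing, $\psi_l\to0$ in $L^2(\mu)$. Thus $\psi_n\to0$ Lebesgue almost everywhere.

Let $\Pi$ be the spectral projection of $\mathcal M$ for the part of its spectrum of modulus at least $1$. It has finite rank by Proposition 3. For $U\in C_c^\infty(\operatorname{int}M)$, the measure $\nu=-\partial_xU\,d\theta\,dx$ has pair $(0,U)$. Therefore
$$c_n:=\int(\mathcal M^n\Pi U)\,\partial_x\psi=\int\psi\circ F^n\,d\nu+o(1).$$

The sequence $c_n$ is a finite linear combination of terms $n^i\xi^n$ with $|\xi|\ge1$. It is bounded, so only terms with $i=0$ and $|\xi|=1$ occur. Their coefficients are the limits of $\frac1n\sum_{j<n}\xi^{-j}c_j$. These vanish by the first paragraph and dominated convergence.

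In particular $\int\Pi U\,\partial_x\psi=0$. Adding constants to $\psi$ changes nothing, so this holds for every smooth $\psi$, and $\Pi U=0$. By density, $\Pi=0$. ∎

The operators $m\mapsto\mathcal P^nm-\rho\int_I m$ are uniformly bounded on $L^1$ and $L^\infty$, and exponentially small on $BV$. By Lemma 1 they are exponentially small on $H_0$. Moreover
$$\mathcal L^n(m,U)=\Big(\mathcal P^nm,\ \mathcal M^nU+\sum_{j<n}\mathcal M^j\mathcal C\mathcal P^{n-1-j}m\Big).$$
Put $V_*=(\rho,(1-\mathcal M)^{-1}\mathcal C\rho)$. By Lemma 4 there is $r_1<1$ such that
$$\Big\|\mathcal L^nV-\Big(\int m\Big)V_*\Big\|_{\mathcal B}\le Cr_1^n\|V\|_{\mathcal B}\qquad\text{for all }V=(m,U)\in\mathcal B. \tag{10}$$

The pair of normalized Lebesgue measure lies in $\mathcal B$. By (A5), the averages of the push-forwards of this measure converge to $\mu$. So $V_*$ is the pair of $\mu$.

### The three conclusions

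Let $\varphi\in C^2(M)$. If $\nu$ has pair $(m,U)$, then $\varphi\nu$ has pair
$$\mathcal Q_\varphi(m,U)=\Big(\varphi(\cdot,-R)\,m+\int_{-R}^RU\partial_y\varphi\,dy,\ \ 1_M\Big(\varphi U+\int_x^RU\partial_y\varphi\,dy\Big)\Big).$$
Lipschitz functions are multipliers, and Lemma 1 applies to integration in $x$ over a bounded interval. So $\|\mathcal Q_\varphi\|_{\mathcal B\to\mathcal B}\le C\|\varphi\|_{C^2}$.

**(1)** Apply (10) to $\mathcal Q_\varphi V_*$ and use (8). This gives
$$|\operatorname{Cor}_n(\varphi,\psi)|\le Cr_1^n\|\varphi\|_{C^2}\|\psi\|_{C^1}.$$
For Hölder functions, mollification at scale $t$ gives the bound $C(t^\gamma+r_1^nt^{-3})\|\varphi\|_\gamma\|\psi\|_\gamma$. Take $t=r_1^{n/4}$.

**(2)** By uniform approximation we may assume that $\psi$ is real and $C^2$, with $\int\psi\,d\mu=0$. We use the standard Nagaev–Guivarc'h perturbation argument.

The family $\mathcal L_t=\mathcal L\mathcal Q_{e^{t\psi}}$ is analytic in $t$. By (10), for small $t$ it has a simple leading eigenvalue separated from the rest of the spectrum. This eigenvalue equals
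$$1+t\langle\mathcal L\mathcal Q_\psi V_*,1\rangle+O(t^2)=1+O(t^2).$$
So for any probability $\nu$ with pair $V\in\mathcal B$, and small real $t$,
$$\int\exp\Big(t\sum_{j<n}\psi\circ F^j\Big)d\nu=\langle\mathcal L_t^nV,1\rangle\le Ce^{Ct^2n}.$$
Markov's inequality, with small $t$ of each sign, proves the claim for $\mu$ and for Lebesgue measure.

**(3)** Let $m$ be a $BV$ probability density. By (9), the pairs of the measures $m(\theta)d\theta\otimes\delta_x$ are bounded in $\mathcal B$, uniformly in $x$. Apply (10) and mollify $\psi$. ∎

## 6. Proof of Theorem A

Assumption (A3) holds when $(a+\alpha)^2<2a$, and (A5) is provided by [AS]. For (A2) we use the following.

**Fact.** *Let $T$ be a piecewise monotone, piecewise $C^1$ map of a finite union of intervals. Suppose that $1/|T'|\in BV$ and that $\inf|(T^n)'|>1$ for some $n$. Suppose also that every interval eventually covers the whole space, up to a finite set. Then (A2) holds for $T$, and $\rho>0$ almost everywhere.*

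By Rychlik [R], the transfer operator is power bounded and quasi-compact on $BV$, and its peripheral eigenvalues are roots of unity. An invariant $BV$ density of any iterate is positive on an interval, hence almost everywhere by the covering property. So every power of the operator has a one-dimensional fixed space, which gives the Fact.

### The map $F_1$

Here (A1) holds with $\lambda=\beta$, and the Fact gives (A2) for every $\beta>1$. It remains to check (A4). Take
$$K=0.085\cdot2\pi\alpha>2\pi\alpha/12\ge K_0.$$

Given $v_{j-1}$, the condition $|v_j|\le K$ and (1) force $|\beta v_{j-1}-2\pi\alpha\cos2\pi\theta_j|\le4K$. So $\cos2\pi\theta_j$ lies in a prescribed interval of length $0.68$.

Let $N$ be the largest number of $g$-preimages of one point whose cosines lie in such an interval. Each gives at most two values of $x_j$. So the sum in (A4) is at most $(2N/\beta)^n$, and we must show that $2N<\beta$.

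On a subinterval of $[0,\pi]$ of length $L$, the cosine varies by at least $1-\cos L$, and $1-\cos(2\pi/5)>0.69$. So in each half of $I$ the allowed $\theta$ form an interval of length less than $1/5$. The preimages are spaced $1/\beta$ apart, hence $N\le2\lceil\beta/5\rceil$.

- If $\beta>20$, then $2N<4\beta/5+4<\beta$.
- If $16<\beta\le20$, then $2N\le16<\beta$.
- If $\beta=16$, we must exclude $N=8$.

In the last case the angles $2\pi\theta$ of the preimages are equally spaced by $\pi/8$ on the circle. If $N=8$, each half circle contains four consecutive allowed angles. Since $\cos\frac\pi{16}-\cos\frac{7\pi}{16}>0.78$, each of the two quadruples contains an angle at distance less than $\pi/16$ from $0$ or from $\pi$. Both angles are near the same one of these points, because their cosines differ by at most $0.68$. They are then distinct and less than $\pi/8$ apart, a contradiction.

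### The map $F_2$

**Coordinates.** Let $Z=\{Q_b^j(0):j\ge1\}$. This is a finite set, and $0\notin Z$. Let $\Theta:I_b\to I$ be the normalized primitive of $\prod_{c\in Z}|\theta-c|^{-1/2}$, and put $q=\Theta\circ Q_b\circ\Theta^{-1}$.

The map $\Theta^{-1}$ is Lipschitz, with derivative in $BV$, and $\Theta$ and $\Theta^{-1}$ preserve null sets. So it suffices to apply Theorem C with
$$g=q^k,\qquad f=a+\alpha\tilde s,\qquad\tilde s=s\circ\Theta^{-1}.$$

By subhyperbolicity, $Q_b$ uniformly expands a metric on $I_b$ comparable to $\Theta'(\theta)|d\theta|$; see [GS, §2.1]. Hence $\lambda=\inf|(q^k)'|\to\infty$ as $k\to\infty$. Also
$$\frac1{|q'(\Theta(\theta))|^2}=\left|\frac{\prod_{c\in Z}(Q_b(\theta)-c)}{4\theta^2\prod_{c\in Z}(\theta-c)}\right|.$$
The quotient is a polynomial, since the numerator vanishes on $Z$ and has a double zero at $0$. So $1/|q'|$ is continuous, has bounded variation, and has finitely many zeros.

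Since $Q_b$ is non-renormalizable, every interval eventually covers $I_b$. So the Fact applies to $q$, and (A2) holds for every $q^k$. Write $\mathcal P_q$ for the transfer operator of $q$.

Each $\mathcal P_q^n1$ is continuous off $\Theta(Z)$, hence so is the uniform limit $\rho\in BV$. Thus $\tilde s(t)=h(\int_0^t\rho)$ is piecewise $C^1$, with $\tilde s'\ne0$ almost everywhere. This gives (A1) for large $k$.

**Orientations equidistribute.** Consider the extension $(t,\varepsilon)\mapsto(q(t),\varepsilon\operatorname{sgn}q'(t))$ on $I\times\{\pm1\}$. Every interval eventually crosses the turning point. Its next image contains a common interval on both sheets, so it eventually covers both sheets.

The Fact therefore applies to this extension. Using it for functions with opposite values on the two sheets, we get, for each $u\in BV$,
$$\mathcal P_q^ku\to\rho\int u,\qquad\mathcal P_q^k\big(u\operatorname{sgn}(q^k)'\big)\to0\qquad\text{uniformly as }k\to\infty. \tag{11}$$

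**Counting fibre itineraries.** Fix $\alpha_0>0$ with $(a+\alpha_0)^2<2a$, and let $\alpha\le\alpha_0$. The sequence $t_0=0$, $t_{i+1}=\sqrt{a-\alpha_0+t_i}$ increases to a limit larger than $a+\alpha_0$. Choose $l$ with $t_l>a+\alpha_0$.

Along a backward orbit, $x_{j+1}^2=f(\theta_{j+1})-x_j$. After $l$ consecutive negative terms, the next term therefore has modulus larger than $\max f$. If that term is positive, it has no preimage.

So a fixed word of length $l+2$ never occurs in the sequence of signs of the $x_j$. There are thus at most $C\Lambda^n$ possible sign sequences of length $n$, where $\Lambda<2$ depends only on $a$.

**Verification of (A4).** Choose $\epsilon>0$ with $\kappa:=\Lambda(\frac12+\epsilon)<1$, and put $u=\rho+\epsilon$. Choose $c_0>0$ and a step function $\iota:I\to\{-1,0,1\}$ such that
$$\iota\,\tilde s'\ge c_0\ \text{ where }\iota\ne0,\qquad\int_{\{\iota=0\}}u<\epsilon .$$
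Take $K=2K_0=2\alpha\|\tilde s'\|_\infty/(\lambda-4)$. For large $k$, independently of $\alpha$, we have $4K<\alpha c_0$.

If $|v_j|\le K$ and $\iota(\theta_j)\ne0$, then (1) shows that $g'(\theta_j)v_{j-1}$ has sign $\iota(\theta_j)$. So, given $v_{j-1}$, the indicator function of the allowed $\theta_j$ is bounded by one of the two functions
$$\chi_\pm=\tfrac12\big(1+1_{\{\iota=0\}}\pm\iota\operatorname{sgn}g'\big).$$

By (11), $\mathcal P_q^k(\chi_\pm u)$ converges uniformly to
$$\tfrac12\rho\int(1+1_{\{\iota=0\}})u\ \le\ (\tfrac12+\epsilon)\rho.$$
Hence, for all large $k$,
$$\mathcal P_q^k(\chi_\pm u)\le(\tfrac12+\epsilon)\,u .$$

Now fix the signs of $x_1,\dots,x_n$. At each backward step, each choice of $\theta_j$ then gives at most one $x_j$. By induction, the preimages in (A4) with these signs satisfy
$$\sum p_n(w)\,u(\theta_n)\le(\tfrac12+\epsilon)^nu(\theta_0).$$
The function $u$ is bounded above and away from zero. Summing over sign sequences gives (A4), and Theorem A follows. ∎

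## 7. Proof of Theorem B

### The upper bound

Gouëzel's theorem [G, Theorem 1.1] concerns non-uniformly expanding maps with a non-degenerate singular set, all of whose iterates are transitive on the attractor. It gives $\Gamma(n)\le Ce^{-\tau\sqrt n}$ if the expansion time and the slow-recurrence times have Lebesgue tails $O(e^{-c\sqrt n})$. The constant $c$ may depend on the recurrence threshold $\epsilon$.

For $F_1$ and $F_2$, Alves and Schnellmann verify non-degeneracy and transitivity [AS, §§2, 4]. They also prove tails $O(e^{-c\sqrt n})$ for expansion and for recurrence to $\{x=0\}$ [AS, §3.1]. Their exponents $1/3$ and $1/9$ come only from the recurrence of the base orbit to a finite set $S$. It suffices to improve that estimate.

Put $D_\delta(\theta)=-\log\operatorname{dist}(\theta,S)$ if $\operatorname{dist}(\theta,S)\le\delta$, and $D_\delta(\theta)=0$ otherwise.

**Lemma 5.** *Assume (A2). For every $\epsilon>0$ there are $\delta,c>0$ such that*
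$$\operatorname{Leb}\Big\{\sum_{j<n}D_\delta\circ g^j>\epsilon n\Big\}=O(e^{-c\sqrt n}).$$

*Proof.* We split time into residue classes, as Viana does in [V]. Let $l=\lceil\sqrt n\rceil$, and fix $\eta>0$ with $re^{\eta/2}<1$. Put $E=\min(D_\delta,\eta l)$ and $W=e^{E/2}$.

Since $\mathcal P^j1\le C$, we have $D_\delta\circ g^j=E\circ g^j$ for all $j<n$ outside a set of measure $Cne^{-\eta l}$.

We have $\|W\|_{BV}\le Ce^{\eta l/2}$ and $\|W-1\|_{L^1(I)}\le C\sqrt\delta$. So the operator $\mathcal Ru=\mathcal P^l(Wu)$ satisfies
$$\Big\|\mathcal Ru-\rho\int u\Big\|_{BV}\le C\big(\sqrt\delta+r^le^{\eta l/2}\big)\|u\|_{BV}.$$
The projection $u\mapsto\rho\int u$ has norm $1$ in a suitable equivalent norm on $BV$. In that norm, $\|\mathcal R\|\le e^{\epsilon/4}$ for small $\delta$ and large $n$. Hence, for each $j<l$,
$$\int\prod_{i<l}W\circ g^{j+il}\,d\theta=\int\mathcal R^l\mathcal P^j1\,d\theta\le Ce^{\epsilon l/4}.$$

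If $\sum_{j<n}E\circ g^j>\epsilon n$, then some residue class modulo $l$ contributes more than $\epsilon n/l\ge\epsilon(l-2)$. By Markov's inequality, this happens on a set of measure $O(le^{-\epsilon l/4})$. ∎

Summing over times larger than $n$ gives the required tail for the recurrence time.

For $F_1$ the lemma applies directly. For $F_2$, apply it to $q^k$ and $\Theta(S)$. Since $\operatorname{dist}(\theta,S)\ge c\operatorname{dist}(\Theta(\theta),\Theta(S))^2$, the estimate transfers to the original coordinate after decreasing $\delta$ and replacing $\epsilon$ by $3\epsilon$. This proves part (1).

### The lower bound

**Choice of $\alpha$.** It is classical that the Misiurewicz–Thurston parameter $a$ is a limit of real parameters $a'$ for which $0$ is periodic under $Q_{a'}$. For $\beta\ge16$, the base map has fixed points $\theta_*=i/(\beta-1)\in(0,1)$ with $\sin2\pi\theta_*$ of either sign. So there are arbitrarily small $\alpha>0$ for which the map on the invariant fibre over some $\theta_*$ is such a $Q_{a'}$.

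Fix one of these $\alpha$, and let $d$ be the period of $0$. The map $Q_{a'}$ is hyperbolic, so the basin of its attracting cycle is open and dense in $[-R,R]$.

**A lower bound for $\mu$.** The measure $\mu$ is obtained in [AS] from the Young tower of [G], whose base has non-empty interior. The invariant density on the base is bounded below [Y, Theorem 1]. So $\mu\ge c\operatorname{Leb}$ on some ball.

The preimages of $\theta_*$ are dense, and the fibre maps are non-constant polynomials. The ball therefore contains a point whose orbit lands on the fibre over $\theta_*$, converges to the cycle, and never meets $\{x=0\}$. This orbit also avoids the discontinuities, since they map to the invariant fibre $\theta=0$.

So $F$ is a local diffeomorphism along this orbit. By invariance, $\mu\ge c'\operatorname{Leb}$ near a point $z_*=(\theta_*,x_*)$, where $x_*\ne0$ may be taken as small as we wish.

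**Contraction of area.** Let $O_m$ be the ball about $z_*$ of radius $\varrho_m=\beta^{-2dm}$, with $m$ large. Forward orbits $(\theta_j,x_j)$ starting in $O_m$ satisfy $|\theta_j-\theta_*|\le\beta^{-dm}$ for $j\le dm$. Hence
$$|x_{d(i+1)}|\le C|x_{di}|^2+C\beta^{-dm}\qquad(i<m).$$
If $x_*$ is small and $m$ is large, induction gives $|x_{di}|\le2|x_*|2^{-i}\le2^{-i}$ for $i\le m$. So for $n\ge dm$,
$$|\det DF^n|\le(4\beta)^n\,2^{-m(m-1)/2}\quad\text{on }O_m.$$

Take $m=\lceil L\sqrt n\rceil$ with $L$ a large constant. Then $\operatorname{Leb}(F^nO_m)\to0$ as $n\to\infty$. By absolute continuity, $\mu(F^nO_m)\to0$.

**The observables.** Let $\varphi(z)=(\varrho_m-|z-z_*|)_+$ and $\psi=1_{F^nO_m}$. Then $\|\varphi\|_\gamma\le2$, and $\psi\circ F^n=1$ on $O_m$. For large $n$,
$$\operatorname{Cor}_n(\varphi,\psi)=\big(1-\mu(F^nO_m)\big)\int\varphi\,d\mu\ \ge\ c''\varrho_m^3 .$$
Since $\varrho_m^3=\beta^{-6dm}$, this gives $\Gamma(n)\ge e^{-C\sqrt n}$. ∎
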